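\documentclass[12pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,booktabs,enumitem,natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\newcommand{\Real}{\mathbb R}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Tc}{\mathcal T}
\newcommand{\ev}{\mathbf e}
\newcommand{\Xv}{\mathbf X}
\newcommand{\one}{\mathbf 1}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\CI}{\widehat{\mathrm{CI}}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\tnorm}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\title{Sharp Dimension Thresholds for Honest Root-$n$ Inference\\ on $Z$-functionals}
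\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast the dimension $d$ may grow if a linear contrast of a regression functional is to have an honest confidence interval of width $O(n^{-1/2})$, without sparsity or a correct model. In linear regression, Chang and Kuchibhotla obtained width $n^{-1/2}+d/n$, and later root-$n$ inference for $d\log^2n=o(n)$. We show that, with four moments on the covariates, the oracle Wald interval can be matched on the whole range $d=o(n)$, and that root-$n$ width persists up to $d=cn$. Neither the range nor the number of moments can be improved. For nonlinear $Z$-functionals the analogous statement is false. In misspecified logistic regression with sub-Gaussian covariates we attain the oracle interval for $d\le cn/\log n$, and prove that no honest interval shrinks at any polynomial rate once $d\gg n/\log n$. With $q\ge4$ moments, the logistic threshold is $n^{(q-2)/(q-1)}$ up to a logarithmic factor.
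\end{abstract}

\section{Introduction}
Let $Z_1,\ldots,Z_n$ be independent draws from a distribution $P$, and let $\theta_0=\theta_0(P)\in\Real^d$ solve
\[
\Eb_P[\psi(Z,\theta_0)]=0_d
\]
for a known function $\psi$. As in \citet{CK24}, we call $\theta_0(P)$ a $Z$-functional and assume no model for $P$. Our target is one contrast $\tau=\xi^\top\theta_0$, where $\xi$ is a fixed unit vector. An interval is \emph{honest} at level $\alpha$ over a class $\Pc$ if its largest miscoverage probability over $\Pc$ is at most $\alpha+o(1)$.

Put $J=\Eb[\nabla_\theta\psi(Z,\theta_0)]$ and $V={\rm Var}(\psi(Z,\theta_0))$. The influence function of $\tau$ is $\varphi(z)=-\xi^\top J^{-1}\psi(z,\theta_0)$, with variance $\sigma^2$. The natural benchmark is the infeasible \emph{oracle interval}
\[
{\rm CI}^{\rm or}_\alpha=\Big[\tau+\frac1n\sum_{i=1}^n\varphi(Z_i)\pm \frac{z_{\alpha/2}\,\sigma}{\sqrt n}\Big].
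\]
We ask for which $d$ an honest interval can match this benchmark, or at least its $n^{-1/2}$ rate.

\citet{CK24} construct honest intervals for $\tau$ by inverting self-normalized tests. In linear regression their Theorems 9 and 10 give width $n^{-1/2}+d/n$, which is the oracle rate only for $d=O(\sqrt n)$. That width bound needs $q\ge8$ moments of the covariates and $d\log^3n=o(n^{1-4/q})$. They point out that root-$n$ inference on the range $d=o(n)$ is unavailable even for linear regression, and they leave open whether general $Z$-functionals have honest intervals on this range. We read the second question as also asking for root-$n$ width, since the real line is always honest. The answer is positive for linear regression and negative in general.

\subsection{Literature Review}
\paragraph{Contrasts in Misspecified Linear Regression.}
Least squares can have a bias of order $d/n$ under misspecification \citep{Mammen93}. Removing the leading bias extends Wald inference to $d\ll n^{2/3}$ \citep{CKR23}, and online stochastic gradient descent reaches $d\lesssim n^{1-\delta}$ \citep{ABG25}. Higher-order influence functions \citep{Robins08} remove the bias with $U$-statistics of order about $\log n$. For bilinear forms in the inverse Gram matrix they are root-$n$ consistent when $d\lesssim n/\log^3n$, under boundedness conditions \citep{Liu17,Liu26}. Related matrix-product statistics appear in \citet{KV18}. The best result known to us is that of \citet{CK26}, who prove efficient asymptotic normality for $d\log^2n=o(n)$ under fourth moments. The regime $d\asymp n$ has been studied within linear models \citep{CJN18,Lu26}.

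\paragraph{Nonlinear Functionals.}
For general $Z$-estimators, the jackknife gives root-$n$ inference when $d\ll n^{2/3}$ \citep{Lin24}. For explicit $m$-smooth functionals, the rate $n^{-1/2}+(d/n)^{m/2}$ is attainable and is minimax over worst-case functionals \citep{Kolt22,KL23}. For infinitely smooth functionals of a mean, \citet{CK26} require at least $d\log^2n=o(n)$. Worst-case lower bounds do not decide the question for a given functional, such as a logistic coefficient. Confidence sets for the whole vector $\theta_0$ are not considered here; see \citet{CTUK25} and \citet{CC26} for progress on the underlying Gaussian approximation.

\subsection{Main Contributions}
Table~\ref{tab} collects the thresholds.

\begin{table}[h]
\centering\small
\caption{Dimension thresholds. In the first row, $K$ is the $L^4$--$L^2$ constant of the covariates, and root-$n$ width is still attainable for $d\le c(K)n$.}\label{tab}
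\smallskip
\begin{tabular}{lll}
\toprule
Regression and covariates & Oracle interval attained & Root-$n$ width impossible\\
\midrule
Linear, four moments & $d=o(n)$ & $d\ge30n/K^4$\\
Logistic, sub-Gaussian & $d\le cn/\log n$ & $d\ge Cn/\log n$\\
Logistic, $q\ge4$ moments & $d=o(n^{\frac{q-2}{q-1}})$ & $d\gg n^{\frac{q-2}{q-1}}(\log n)^{\frac q{q-1}}$\\
\bottomrule
\end{tabular}
\end{table}

\paragraph*{The Whole Range in Linear Regression.}
Our main result, Theorem~\ref{thm:lm}, gives an interval that is asymptotically equivalent to ${\rm CI}^{\rm or}_\alpha$ whenever $d=o(n)$. The estimator makes one pass of minibatch gradient descent and averages the outcome over all orders of the minibatches. The main new step is Lemma~\ref{lem:chain}: in a symmetrized product of rank-one matrices, a cross term costs $\sqrt d$ rather than $d$. This gain removes the logarithmic loss. Theorem~\ref{thm:lmlow} shows that both $d=o(n)$ and the fourth moment are necessary.

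\paragraph*{Smooth $Z$-functionals up to $d\asymp n/\log n$.}
Theorem~\ref{thm:z} gives bias corrections of every order for general estimating equations. The dependence on the order is explicit enough to reach $d=cn/\log n$.

\paragraph*{A Barrier in Logistic Regression.}
Theorems~\ref{thm:glm} and~\ref{thm:glmlow} locate the thresholds for logistic regression. In particular, the range in Theorem~\ref{thm:z} is optimal up to a constant.

\subsection{Outline}
Section~\ref{sec:general} defines the intervals and treats general $Z$-functionals. Section~\ref{sec:app} contains the upper and lower bounds for linear and logistic regression. Section~\ref{sec:conc} lists what remains open. All proofs are in the appendices.

\paragraph{Notations}
We write $\norm{\cdot}$ for the Euclidean norm and for the operator norm of a matrix or multilinear map, and $\norm{\cdot}_{L^p}$ for the $L^p$ norm of a random variable. Suprema over $u$ or $w$ run over unit vectors. The first basis vector is $\ev_1$, the upper $\alpha$-quantile of the standard normal distribution function $\Phi$ is $z_\alpha$, and ${\rm Haus}$ is the two-sided Hausdorff distance. The positive constants $c,C$ may change between lines. Throughout, $n\ge4$ is even and
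\[
r=\sqrt{(d+\log n)/n}.
\]

\section{Inference for One-Dimensional Contrasts}\label{sec:general}
\subsection{Construction based on Cross-Fitting}
Split the sample into halves $\Dc_1,\Dc_2$ with empirical measures $\Pb_1,\Pb_2$, and let $\Pb_n=(\Pb_1+\Pb_2)/2$. From $\Dc_2$ compute pilot estimators $\tilde\theta$ of $\theta_0$ and $Q$ of $J^{-1}$, and put $\hat\varphi_1(z)=-\xi^\top Q\psi(z,\tilde\theta)$. From $\Dc_1$ and the pilots compute a corrected estimator $\hat\theta_1$, specified below. Any estimator that is undefined is set to zero. Exchanging the halves gives $\hat\varphi_2$ and $\hat\theta_2$. All our intervals have the form
\begin{equation}\label{eq:ci}
\CI_\alpha=\Big[\hat\tau\pm\frac{z_{\alpha/2}\,\hat\sigma}{\sqrt n}\Big],\qquad
\hat\tau=\frac{\xi^\top(\hat\theta_1+\hat\theta_2)}2,\qquad
\hat\sigma^2=\frac{\Pb_1\hat\varphi_1^2+\Pb_2\hat\varphi_2^2}2.
\end{equation}
We call the interval \emph{$t$-accurate} if, for every $\alpha\in(0,1)$,
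\[
\big|\Pb(\tau\notin\CI_\alpha)-\alpha\big|\le t
\quad\text{and}\quad
\Pb\Big({\rm Haus}(\CI_\alpha,{\rm CI}^{\rm or}_\alpha)>\frac{(1+z_{\alpha/2})\sigma t}{\sqrt n}\Big)\le t.
\]
Thus $o(1)$-accuracy over a class means asymptotically exact coverage and oracle width, uniformly over that class. Accuracy is governed by
\[
\Delta=\sqrt n\,\big|\xi^\top\hat\theta_1-\tau-\Pb_1\varphi\big|+\{\Pb_1(\hat\varphi_1-\varphi)^2\}^{1/2}.
\]

\begin{proposition}\label{prop:acc}
Suppose that $\sigma>0$, that $\norm{\varphi}_{L^s}\le L\sigma$ for some $s\in(2,4]$, and that $\Pb(\Delta>\sigma t)\le t$. Then \eqref{eq:ci} is $C(t+n^{-\frac{s-2}{s+2}})$-accurate, where $C=C(s,L)$.
\end{proposition}

\subsection{Non-asymptotic Coverage and Width Guarantees}\label{sec:tree}
Fix an integer $M\ge1$. Let $\psi^{(m)}=\nabla^m_\theta\psi/m!$, viewed as a symmetric $m$-linear map into $\Real^d$, and define
\[
f_1(z)=I_d-Q\psi^{(1)}(z,\tilde\theta),\qquad f_m(z)=-Q\psi^{(m)}(z,\tilde\theta)\quad(m\ne1).
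\]
The pilot error $\theta_0-\tilde\theta$ is a fixed point of $h\mapsto h-Q\,\Eb_Z[\psi(Z,\tilde\theta+h)]$, whose Taylor coefficients are $\Eb_Z f_m(Z)$. We expand this fixed point over trees and estimate each term without bias. Tree-indexed corrections of moment conditions are also used by \citet{BJNW26}, and independent blocks for Taylor terms by \citet{KL23}.

Let $\Tc_M$ be the set of finite ordered rooted trees in which each vertex has at most $M$ children. For $T\in\Tc_M$ with $|T|=k$ vertices, give each vertex its own block of $\lfloor n/(2k)\rfloor$ observations from $\Dc_1$, the blocks being disjoint. Work upward from the leaves. A vertex whose children have values $v_1,\ldots,v_m$ $(m\ge0)$ takes as its value the average of $f_m(Z_i)[v_1,\ldots,v_m]$ over its block. Let $\hat v(T)$ be the value of the root, and set
\begin{equation}\label{eq:tree}
\hat\theta_1=\tilde\theta+\sum_{T\in\Tc_M:\,|T|\le2M}\hat v(T).
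\end{equation}
There are at most $4^k$ trees with $k$ vertices, so the sum has polynomially many terms when $M=O(\log n)$.

For a square-integrable random vector $v$, put $\sd(v)=\norm{{\rm Var}(v)}^{1/2}$ and
\[
\tnorm{v}_m=\sqrt m\,\norm{\Eb v}+\sqrt{d+m}\,\sd(v).
\]
We use the following conditions, with a constant $K\ge1$.
\begin{enumerate}[label=\textbf{(Z\arabic*)},leftmargin=1.4cm]
\item\label{Z1} $\norm{J^{-1}}\le K$, and $\psi(z,\cdot)$ is $M+1$ times continuously differentiable on the ball $\norm{\theta-\theta_0}\le1/K$. Write $\mu^{(m)}(\theta)=\Eb\psi^{(m)}(Z,\theta)$. For $\theta$ in this ball, $0\le m\le M+1$, unit vectors $u$, and independent $Z,v_1,\ldots,v_m$,
\begin{align}
\big\|u^\top\psi^{(m)}(Z,\theta)[v_1,\ldots,v_m]\big\|_{L^2}&\le K^{m+1}\textstyle\prod_{i=1}^m\tnorm{v_i}_m,\label{eq:Za}\\
\big\|\sup\nolimits_w u^\top\mu^{(m)}(\theta)[w,v_2,\ldots,v_m]\big\|_{L^2}&\le K^{m+1}\textstyle\prod_{i=2}^m\tnorm{v_i}_m\qquad(m\ge1).\label{eq:Zb}
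\end{align}
\item\label{Z2} The event $\Ec=\{\norm{\tilde\theta-\theta_0}\le Kr,\ \norm{I_d-QJ}\le Kr\}$ has probability at least $1-\delta$.
\end{enumerate}
Since $\tnorm{v}_m^2\ge\Eb\norm v^2$, both inequalities in \ref{Z1} hold if the left side of \eqref{eq:Za} is at most $K^{m+1}$ for fixed unit vectors $v_i$. The extra factor $\sqrt m$ leaves room for the moment growth of sub-Gaussian covariates.

\begin{theorem}\label{thm:z}
Assume \ref{Z1} and \ref{Z2} with $1\le M\le\lceil\log n\rceil$. There are $c,C$ depending only on $K$ such that, if $Mr^2\le c$, the estimator \eqref{eq:tree} satisfies
\[
\Eb[\Delta^2\mid\Dc_2]^{1/2}\le C\epsilon\quad\text{on }\Ec,\qquad\text{where}\quad\epsilon=r+\sqrt n\,r\,(CMr^2)^{M/2}.
\]
If also $\sigma\ge1/K$ and $\norm\varphi_{L^s}\le K\sigma$ for some $s\in(2,4]$, then \eqref{eq:ci} is $C'(\epsilon^{2/3}+\delta+n^{-\frac{s-2}{s+2}})$-accurate, where $C'=C'(K,s)$.
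\end{theorem}

For fixed $M$, $\epsilon\to0$ when $d=o(n^{M/(M+1)})$, the exponent known for explicit smooth functionals. For $M=\lceil\log n\rceil$ and $(d+\log n)\log n\le cn$ with $c$ small, we have $\epsilon\le2r\to0$. Theorem~\ref{thm:glmlow} shows that this logarithm cannot be removed under \ref{Z1} and \ref{Z2}.

\section{Applications}\label{sec:app}
For the lower bounds take $\xi=\ev_1$. Define the \emph{minimax width} $w_n(\Pc)$ as the infimum of those $w$ for which some interval, under every $P\in\Pc$, covers $\tau(P)$ with probability at least $0.9$ and has length at most $w$ with probability at least $1/2$.

\subsection{High-dimensional Misspecified Linear Model}\label{sec:lm}
Let $\psi((x,y),\theta)=-x(y-x^\top\theta)$, so that $J=\Sigma=\Eb[XX^\top]$ and $\theta_0=\Sigma^{-1}\Eb[XY]$. Write $\varepsilon=Y-X^\top\theta_0$; then $V=\Eb[\varepsilon^2XX^\top]$.
\begin{enumerate}[label=\textbf{(LM\arabic*)},leftmargin=1.8cm]
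\item\label{LM1} $\Sigma$ is invertible, $\sup_u\norm{u^\top\Sigma^{-1/2}X}_{L^4}\le K$, and $V\preceq\nu^2\Sigma$ for some $\nu>0$.
\item\label{LM2} $\nu^2\xi^\top\Sigma^{-1}\xi\le L^2\sigma^2$, and $\norm{\varphi}_{L^s}\le L\sigma$ for some $s\in(2,4]$.
\end{enumerate}
These follow from the two linear-model assumptions of \citet{CK24} when their covariate moment index $q_x$ is at least four. No bound on the condition number of $\Sigma$ is needed.

\subsubsection{Inference for Linear Contrasts}
Let $\tilde\theta$ be the least squares estimator on $\Dc_2$. Let $Q=\tilde\Sigma^{-1}$, where $\tilde\Sigma$ is the median-of-means estimator of Lemma~\ref{lem:mom} on $\Dc_2$. Put $B=\lceil\log_2n\rceil$ and take $B$ disjoint blocks of $\Dc_1$, each of size $\lfloor n/(2B)\rfloor$. If $\bar\psi_b$ is the average of $\psi$ over block $b$, then $G_b(\theta)=\theta-Q\bar\psi_b(\theta)$ is a preconditioned gradient step. Define
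\begin{equation}\label{eq:shuffle}
\boxed{\ \hat\theta_1=\frac1{B!}\sum_{\pi}G_{\pi(B)}\circ\cdots\circ G_{\pi(1)}(\tilde\theta)\ }
\end{equation}
where $\pi$ runs over all permutations of the blocks. The construction does not use $K$, $L$, $\nu$ or $s$.

\begin{theorem}\label{thm:lm}
There are universal constants $c,C$ for which the following holds. Assume \ref{LM1} and $K^4(d+\log^2n)\le cn$. Then there is a $\Dc_2$-measurable event $\Ec$ with $\Pb(\Ec)\ge1-1/n$ such that \eqref{eq:shuffle} satisfies
\begin{equation}\label{eq:lm}
\Eb[\Delta^2\one_\Ec]^{1/2}\le CK^2\nu\,(\xi^\top\Sigma^{-1}\xi)^{1/2}\sqrt{\frac{d+\log n}n}.
\end{equation}
If \ref{LM2} also holds, then \eqref{eq:ci} is $t$-accurate with
\[
t=C(K,L,s)\Big\{\Big(\frac{d+\log n}n\Big)^{1/3}+n^{-\frac{s-2}{s+2}}\Big\}.
\]
\end{theorem}

Hence the interval is honest and has the oracle width for every $d=o(n)$, with no factor $\sqrt2$ from sample splitting. The theorem also applies in the proportional regime. The estimator $\hat\tau$ is root-$n$ consistent for $d\le cn/K^4$. For $d\le c(K,L,s,\alpha)n$ and large $n$, the interval $\CI_{\alpha/2}$ has coverage at least $1-\alpha$ and width $O_P(\sigma/\sqrt n)$.

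\begin{remark}[Computation]
Because the maps $G_b$ are affine, the subset recursion of \citet{HK62} evaluates \eqref{eq:shuffle} exactly. Set $\theta(\emptyset)=\tilde\theta$ and $\theta(S)=|S|^{-1}\sum_{b\in S}G_b(\theta(S\setminus\{b\}))$. Then $\hat\theta_1=\theta(\{1,\ldots,B\})$. Since $2^B\le2n$, this takes $O(nd^2\log n)$ operations given the pilots. We do not claim that $\tilde\Sigma$ is computable in polynomial time. Any pilot satisfying the conclusion of Lemma~\ref{lem:mom} may replace it, for instance the sample Gram matrix when $X$ is sub-Gaussian.
\end{remark}

\subsubsection{Optimality}
Let $\Pc_q^{\rm LM}(K)$ consist of the laws with $I_d\preceq\Sigma\preceq2I_d$, $\Sigma\preceq V\preceq2\Sigma$, $\sup_u\norm{u^\top X}_{L^q}\le K$, and $\norm{\varepsilon}_{L^p}\le2\sqrt p$ for all $p\ge1$. On $\Pc_4^{\rm LM}(K)$, conditions \ref{LM1} and \ref{LM2} hold with $s=3$ and constants depending only on $K$.

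\begin{theorem}\label{thm:lmlow}
\begin{enumerate}
\item If $K^4\ge3$ and $K^4d\ge30n$, then $w_n(\Pc_4^{\rm LM}(K))=\infty$.
\item If $K^4\ge3$ and $\limsup d/n>0$, then no interval whose length is $(2z_{\alpha/2}+o_P(1))\sigma/\sqrt n$, uniformly over $\Pc_4^{\rm LM}(K)$, is honest at level $\alpha$ over that class.
\item If $2\le q<4$, $K\ge2$ and $2\le d\le n$, then
\[
w_n(\Pc_q^{\rm LM}(K))\ge\frac1{10}\Big(\frac{d-1}{n^2}\Big)^{\frac{q-1}{q+2}}.
\]
\end{enumerate}
\end{theorem}

The first two parts are standard Gaussian calculations. They show that the range in Theorem~\ref{thm:lm} is sharp, including the power of $K$. The third part rules out root-$n$ width when $d\gg n^{(3q-6)/(2q-2)}$. This exponent is below one for every $q<4$, so four moments are needed even with sub-Gaussian residuals.

\subsection{High-dimensional Misspecified Logistic Model}
Let $Y\in\{0,1\}$, $\ell(t)=\log(1+e^t)$ and $\psi((x,y),\theta)=-x(y-\ell'(x^\top\theta))$. For $q\ge4$, let $\Pc_q^{\rm GLM}(K)$ consist of the laws for which $\theta_0$ exists,
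\[
J\succeq I_d/K,\qquad V\succeq I_d/K,\qquad\sup\nolimits_u\norm{u^\top X}_{L^q}\le K.
\]
The sub-Gaussian class $\Pc_{\rm sG}^{\rm GLM}(K)$ is defined by replacing the last condition with $\sup_u\norm{u^\top X}_{L^p}\le K\sqrt p$ for all $p\ge1$.

Let $\tilde\theta$ be the logistic maximum likelihood estimator on one half of $\Dc_2$. On the other half, apply Lemma~\ref{lem:mom} to the vectors $\ell''(X_i^\top\tilde\theta)^{1/2}X_i$, and let $Q$ be the inverse of the resulting matrix. We use the tree estimator \eqref{eq:tree}.

\begin{theorem}\label{thm:glm}
The constants below depend only on $K$, and on $q$ in the second part.
\begin{enumerate}
\item Let $M=\lceil\log n\rceil$ and $(d+\log n)\log n\le cn$. On $\Pc_{\rm sG}^{\rm GLM}(K)$, the interval \eqref{eq:ci} is $Cr^{2/3}$-accurate.
\item Let $q\ge4$ and $M=\lceil q\rceil-2$. On $\Pc_q^{\rm GLM}(K)$, it is $C(r+\sqrt n\,r^{q-1}+n^{1/q-1/2})^{1/2}$-accurate.
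\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:glmlow}
Let $1+128\log n\le d\le n$.
\begin{enumerate}
\item There are universal constants $K_0,C$ such that, for $K\ge K_0$,
\[
w_n(\Pc_{\rm sG}^{\rm GLM}(K))\ge\exp\Big(-C\sqrt{\frac{n\log n}d}\,\Big).
\]
\item For $q\ge4$ there are $K_0,c$ depending only on $q$ such that, for $K\ge K_0$,
\[
w_n(\Pc_q^{\rm GLM}(K))\ge c\,(d/n)^{(q-1)/2}(\log n)^{-q/2}.
\]
\end{enumerate}
\end{theorem}

In the sub-Gaussian class, the minimax width is therefore $O(n^{-1/2})$ for $d\le cn/\log n$, and at least $n^{-o(1)}$ for $d\gg n/\log n$. The hard distributions have an intercept and are otherwise close to Gaussian: their density with respect to a standard Gaussian design with an independent fair label lies in $[1/2,3/2]$.

\section{Conclusions}\label{sec:conc}
In misspecified linear regression with four moments, oracle inference for a contrast is possible exactly when $d=o(n)$. In logistic regression root-$n$ inference fails earlier, at a dimension determined by the tails of the covariates.

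Several finer questions remain open. We do not determine the exact minimax width in logistic regression above the threshold, and a logarithmic gap remains in the threshold under finite moments. We prove no upper bound matching Theorem~\ref{thm:lmlow} for $q<4$. With fewer than four moments, or for $cn<d\le n/2$, the self-normalized interval of \citet{CK24} has a coverage guarantee that we do not prove for \eqref{eq:ci}.

\appendix
\numberwithin{equation}{section}
\section{Proofs of Theorems}
We use the inequality of \citet{vBE65} in the following form. For i.i.d.\ random vectors $U_i$ and $1\le p\le2$,
\begin{equation}\label{eq:vbe}
\Big(\Eb\Big\|\frac1N\sum_{i=1}^N(U_i-\Eb U_i)\Big\|^p\Big)^{1/p}\le2N^{1/p-1}(\Eb\norm{U_1}^p)^{1/p}.
\end{equation}
It holds in every dimension, by symmetrization and $(\sum_i\norm{U_i}^2)^{p/2}\le\sum_i\norm{U_i}^p$.

\subsection{Proof of Proposition~\ref{prop:acc}}
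Let $t'=t+n^{-(s-2)/(s+2)}$ and $z=z_{\alpha/2}$. We may assume $t'\le1/4$. By \eqref{eq:vbe} with $p=s/2$,
\[
\Pb(|\Pb_n\varphi^2/\sigma^2-1|>t')\le Cn^{1-s/2}(t')^{-s/2}\le Ct'.
\]
The hypothesis on $\Delta$ holds for both halves by symmetry. So, outside an event of probability $Ct'$,
\[
\sqrt n\,|\hat\tau-\tau-\Pb_n\varphi|\le\sigma t'\quad\text{and}\quad|\hat\sigma-\sigma|\le2\sigma t'.
\]
This gives the Hausdorff bound. It also places the miscoverage event between the two events $\{\sqrt n|\Pb_n\varphi|/\sigma>z\pm2(1+z)t'\}$. The Berry--Esseen error for these is at most $Cn^{1-\min(s,3)/2}\le Ct'$. Their Gaussian probabilities differ from $\alpha$ by at most $C(1+z)t'\exp(-(z-1)_+^2/8)\le Ct'$.\qed

\subsection{Proof of Theorem~\ref{thm:z}}
Condition on $\Dc_2$ and suppose that $\Ec$ holds. For small $c$ we have $Kr\le1/K$, and then $\norm Q\le2K$ and $\norm{Q-J^{-1}}\le K^2r$. Put $F_m=\Eb f_m(Z)$. By \eqref{eq:Zb}, $\norm{\mu^{(m)}(\theta)}\le K^{m+1}m^{(m-1)/2}$ for $m\ge1$. Integrating derivatives along the segment from $\theta_0$ to $\tilde\theta$ gives
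\begin{equation}\label{eq:F}
\norm{F_0}+\norm{F_1}+\norm{\hat\varphi_1-\varphi}_{L^2}\le Cr,\qquad\norm{F_m}\le C^mm^{(m-1)/2}\quad(2\le m\le M).
\end{equation}

If the root of $T$ has subtrees $T_1,\ldots,T_m$, define $v(T)=F_m[v(T_1),\ldots,v(T_m)]$. The blocks are independent, so $\Eb\hat v(T)=v(T)$. Let $e(T)$ be the sum of $\max(1,m-1)$ over the non-leaf vertices, where $m$ is the number of children. Since $\max(1,m-1)\ge m/2$, we have $e(T)\ge(|T|-1)/2$. For a large constant $C_1$, put $\omega_k(T)=C_1^{2|T|-1}(\sqrt k\,r)^{e(T)}$. For $m\ge1$,
\begin{equation}\label{eq:omega}
\omega_k(T)=C_1^{m+1}(\sqrt k\,r)^{\max(1,m-1)}\prod_{i=1}^m\omega_k(T_i).
\end{equation}
Induction with \eqref{eq:F} and \eqref{eq:omega} shows that
\begin{equation}\label{eq:vT}
\norm{v(T)}\le r\,\omega_k(T)\quad\text{if no vertex of $T$ has more than $k$ children.}
\end{equation}
The constant $c$ is chosen after $C_1$.

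\paragraph{Bias.}
By \eqref{eq:vT} with $k=M$,
\begin{equation}\label{eq:level}
\sum_{T\in\Tc_M:\,|T|=j}\norm{v(T)}\le Cr(C\sqrt M\,r)^{(j-1)/2}.
\end{equation}
Thus $\bar h=\sum_{T\in\Tc_M}v(T)$ converges absolutely and $\norm{\bar h}\le Cr$. Grouping the trees by the degree of the root shows that $\bar h$ is a fixed point of $F(h)=\sum_{m=0}^MF_m[h,\ldots,h]$. Let $h_0=\theta_0-\tilde\theta$. On a ball $\norm h\le Cr$ containing $\bar h$ and $h_0$, the Lipschitz constant of $F$ is at most
\[
Cr+\sum_{m=2}^Mm\,C^m(C\sqrt M\,r)^{m-1}\le1/2.
\]
Therefore $\norm{\bar h-h_0}\le2\norm{F(h_0)-h_0}$. Summing \eqref{eq:level} over $j>2M$, we obtain
\begin{equation}\label{eq:bias}
\norm{\Eb\hat\theta_1-\theta_0}\le2\norm{F(h_0)-h_0}+Cr(CMr^2)^{M/2}.
\end{equation}
Now $F$ is the Taylor polynomial of $h\mapsto h-Q\mu^{(0)}(\tilde\theta+h)$, and this map fixes $h_0$. Taylor's formula with integral remainder gives
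\[
\norm{F(h_0)-h_0}\le2K^{M+3}(M+1)^{M/2}(Kr)^{M+1}\le Cr(CMr^2)^{M/2}.
\]

\paragraph{Fluctuations.}
Fix a tree with $k\in[2,2M]$ vertices. Its blocks have size at least $n/(4k)$. In this paragraph, $\hat v(T)$ for a subtree $T$ is computed from these same blocks. We claim that
\begin{equation}\label{eq:sd}
\sd(\hat v(T))\le\sqrt{k/n}\;\omega_k(T).
\end{equation}
For a leaf this is \eqref{eq:Za} with $m=0$. Suppose it holds for the subtrees $T_1,\ldots,T_m$ of $T$, and abbreviate $\hat v_i=\hat v(T_i)$, $v_i=v(T_i)$ and $\omega_i=\omega_k(T_i)$. Since $m\le k$ and $d+m\le2(d+\log n)$, \eqref{eq:vT} and \eqref{eq:sd} give $\tnorm{v_i}_m\le\tnorm{\hat v_i}_m\le3\sqrt k\,r\,\omega_i$. With $\hat F_m$ the block average of $f_m$ at the root of $T$,
\begin{equation}\label{eq:tele}
\hat v(T)-v(T)=(\hat F_m-F_m)[\hat v_1,\ldots,\hat v_m]+\sum_{i=1}^mF_m[\hat v_1,\ldots,\hat v_{i-1},\hat v_i-v_i,v_{i+1},\ldots,v_m].
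\end{equation}
Take the inner product with a unit vector. Given the $\hat v_i$, the first term is a centered average. By \eqref{eq:Za} its $L^2$ norm is at most
\[
4K^{m+2}\sqrt{k/n}\,(3\sqrt k\,r)^m\textstyle\prod_l\omega_l.
\]
If $m=1$, the second term has $L^2$ norm at most $\norm{F_1}\sd(\hat v_1)\le Cr\sqrt{k/n}\,\omega_1$. If $m\ge2$, condition on all arguments of the $i$th summand except $\hat v_i-v_i$. The summand is then a fixed linear functional of $\hat v_i-v_i$, so \eqref{eq:Zb} bounds its $L^2$ norm by
\[
2K^{m+2}\sd(\hat v_i)\,(3\sqrt k\,r)^{m-1}\textstyle\prod_{l\ne i}\omega_l.
\]
As $\sqrt k\,r\le1$, comparison with \eqref{eq:omega} proves \eqref{eq:sd} for $C_1$ large in terms of $K$.

A tree with $k\ge2$ vertices has $e(T)\ge1+(k-3)_+/2$. The centered contribution of all such trees to $\xi^\top\hat\theta_1$ therefore has $L^2$ norm at most
\[
\frac r{\sqrt n}\sum_{k=2}^{2M}k\,(4C_1^2)^k(\sqrt{2M}\,r)^{(k-3)_+/2}\le\frac{Cr}{\sqrt n}.
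\]
The centered contribution of the one-vertex tree is $(\Pb_1-P)\hat\varphi_1$. By \eqref{eq:F}, it is within $Cr/\sqrt n$ of $\Pb_1\varphi$ in $L^2$. Together with \eqref{eq:F} and the bias bound, this proves the bound on $\Delta$. Markov's inequality then gives the hypothesis of Proposition~\ref{prop:acc} with $t=C\epsilon^{2/3}+\delta$.\qed

\subsection{Proof of Theorem~\ref{thm:lm}}
Replace $X$, $\theta$, $\xi$ and $Q$ by $\Sigma^{-1/2}X$, $\Sigma^{1/2}\theta$, $\Sigma^{-1/2}\xi$ and $\Sigma^{1/2}Q\Sigma^{1/2}$. This leaves $\Delta$ unchanged. By homogeneity we may therefore assume $\Sigma=I_d$ and $\norm\xi=1$.

Let $\Ec$ be the event of Lemma~\ref{lem:mom}, and put $A=I_d-Q$, $e_0=\tilde\theta-\theta_0$ and $\tilde\nu=\nu+K^2\norm{e_0}$. On $\Ec$ we have $\norm A\le CK^2r\le1/2$ and $\norm{e_0}\le8\norm{\Pb_2(X\varepsilon)}$. Since ${\rm tr}(V)\le\nu^2d$ and $K^4d\le n$,
\begin{equation}\label{eq:e0}
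\Eb[\norm{e_0}^2\one_\Ec]\le128\nu^2d/n,\qquad\Eb[\tilde\nu^2\one_\Ec]\le C\nu^2.
\end{equation}
Until the last step, condition on $\Dc_2$ and suppose that $\Ec$ holds.

\paragraph{Expansion.}
Let $m=\lfloor n/(2B)\rfloor$ and $N=Bm\ge n/4$. Let $\overline W_b$ and $\bar g_b$ be the averages of $XX^\top-I_d$ and $X\varepsilon$ over block $b$. The step $G_b$ maps the error $e=\theta-\theta_0$ to $Ae-Q\overline W_be+Q\bar g_b$. After $B$ steps in the order $\pi$, the error is
\begin{multline}\label{eq:expand}
A^Be_0+\sum_{j=1}^B(-1)^{j-1}\sum_{1\le t_1<\cdots<t_j\le B}
(A^{B-t_j}Q)\,\overline W_{\pi(t_j)}\,(A^{t_j-t_{j-1}-1}Q)\cdots\\
\cdots\overline W_{\pi(t_2)}\,(A^{t_2-t_1-1}Q)\,\big(\bar g_{\pi(t_1)}-\overline W_{\pi(t_1)}A^{t_1-1}e_0\big).
\end{multline}
For $j=1$ the summand is $A^{B-t_1}Q(\bar g_{\pi(t_1)}-\overline W_{\pi(t_1)}A^{t_1-1}e_0)$. Multiply by $\xi^\top$ and average over $\pi$. This gives $\xi^\top\hat\theta_1-\tau=\sum_{j=0}^BR_j$, where $R_j$ collects the terms of order $j$. Since $2^{-B}\le1/n$, we have $|R_0|\le\tilde\nu/n$.

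\paragraph{The linear term.}
Let $\overline W$ and $\bar g$ be the averages over all $N$ observations. As $\sum_{t=1}^BA^{B-t}Q=I_d-A^B$,
\[
R_1=\xi^\top\bar g-\xi^\top A^B\bar g-\sum_{t=1}^B\xi^\top A^{B-t}Q\,\overline WA^{t-1}e_0.
\]
The variance of $\xi^\top\bar g-\Pb_1\varphi$ is $\sigma^2(1/N-2/n)\le C\nu^2B/n^2$. The other two terms have $L^2$ norms at most $\nu/(n\sqrt N)$ and $3BK^2\norm{e_0}/(n\sqrt N)$. Hence
\[
\norm{R_1-\Pb_1\varphi}_{L^2}\le C\tilde\nu r/\sqrt n.
\]

\paragraph{The higher-order terms.}
Fix $j\ge2$ and $t_1<\cdots<t_j$. The corresponding term of \eqref{eq:expand} contains $j$ matrices of the form $A^kQ$, each of norm at most $\frac32\,2^{-k}$. Divide each matrix by this bound. The $j$ exponents determine $(t_1,\ldots,t_j)$, so the products of the bounds sum to at most $3^j$ over all choices of the $t_l$.

It remains to bound one normalized term $U$, averaged over $\pi$. Put $(B)_j=B!/(B-j)!$. Expanding the block averages gives
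\[
U=\frac1{(B)_j\,m^j}\sum_SH_S.
\]
Here $S$ runs over the $\binom Bjm^j$ sets of $j$ observations from distinct blocks. The variable $H_S$ is the statistic of Lemma~\ref{lem:chain} on $S$, with $\eta=\varepsilon-X^\top A^{t_1-1}e_0$, for which $\sup_u\norm{\eta\,u^\top X}_{L^2}\le\tilde\nu$. Each $H_S$ is centered in each of its observations, so distinct $H_S$ are orthogonal. Let $D=d+B\sqrt d\le C(d+\log^2n)$. By Lemma~\ref{lem:chain} and $(B)_j\ge(B/e)^j$,
\[
\Eb U^2=\frac{\Eb H_S^2}{j!\,(B)_j\,m^j}\le j\,\tilde\nu^2\,\frac{e^2K^4d}{N^2}\Big(\frac{eK^4D}N\Big)^{j-2}.
\]
For a small universal $c$ we have $9eK^4D/N\le1/4$. It follows that
\[
\sum_{j=2}^B\norm{R_j}_{L^2}\le\frac{9e\tilde\nu K^2\sqrt d}N\sum_{j\ge2}\sqrt j\;2^{-(j-2)}\le\frac{C\tilde\nu K^2r}{\sqrt n}.
\]

\paragraph{Conclusion.}
We have $\hat\varphi_1-\varphi=-(A\xi)^\top X\varepsilon-(\xi^\top QX)(X^\top e_0)$, whose $L^2$ norm is at most $CK^2(\nu r+\norm{e_0})$. Altogether, $\Eb[\Delta^2\mid\Dc_2]^{1/2}\le CK^2(\tilde\nu r+\norm{e_0})$ on $\Ec$. Now \eqref{eq:e0} gives \eqref{eq:lm}. Under \ref{LM2} the right side of \eqref{eq:lm} is at most $CK^2L\sigma r$. Markov's inequality and Proposition~\ref{prop:acc}, with $t=C(K,L)r^{2/3}$, finish the proof.\qed

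\subsection{Proof of Theorem~\ref{thm:lmlow}}
\paragraph{Parts 1 and 2.}
Let $G\sim\Nc(0,I_d)$, $U\sim{\rm Bernoulli}(\varpi)$ and $\zeta\sim\Nc(0,1)$ be independent. Put $X=\varpi^{-1/2}UG$ and $Y=X^\top\theta_0+\zeta$. Then $\Sigma=V=I_d$ and $\norm{u^\top X}^4_{L^4}=3/\varpi$. Let $\Xv$ be the design matrix. Under the prior $\theta_0\sim\Nc(0,\kappa^2I_d)$, the posterior of $\tau$ is normal with variance $s_\kappa^2=\ev_1^\top(\Xv^\top\Xv+\kappa^{-2}I_d)^{-1}\ev_1$. An interval of length at most $w$ has posterior mass at most $2\Phi(w/(2s_\kappa))-1$. Letting $\kappa\to\infty$, every interval $\CI$ satisfies
\begin{equation}\label{eq:bayes}
\inf_{\theta_0}\Pb(\tau\in\CI,\ |\CI|\le w)\le\Eb[2\Phi(w/(2s_\infty))-1].
\end{equation}
If $\Xv$ has fewer than $d$ nonzero rows, then $\ev_1$ is almost surely outside its row space and $s_\infty=\infty$.

For part 1 take $\varpi=3/K^4$. The right side of \eqref{eq:bayes} is at most $n\varpi/d\le0.1$. An interval admissible in the definition of $w_n$ would make the left side at least $0.4$.

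For part 2 take $\varpi=1$, so that $\sigma=1$ and $s_\infty^{-2}\sim\chi^2_{(n-d+1)_+}$. Along a subsequence with $d/n\ge\gamma\in(0,1)$, \eqref{eq:bayes} bounds the limiting worst-case coverage by $2\Phi(z_{\alpha/2}\sqrt{1-\gamma})-1<1-\alpha$.

\paragraph{Part 3.}
Put $p=d-1$, $\rho=(n^2/p)^{1/(q+2)}$ and $\varpi=\rho^{-q}$. Let $G\sim\Nc(0,I_p)$, $U\sim{\rm Bernoulli}(\varpi)$ and $\zeta\sim\Nc(0,1)$ be independent, and let $R=\rho^U$. For $j\in\{0,1\}$ and $\gamma\in\Real^p$, define
\[
X=R\,(1,G^\top)^\top,\qquad Y=R\,G^\top\gamma+jU/5+\zeta.
\]
Then $\Sigma=\Eb[R^2]I_d$ with $1\le\Eb R^2\le2$, and $\norm{u^\top X}_{L^q}\le2^{1/q}3^{1/4}<2$. The projection parameter is
\[
\theta_0=(j\delta,\gamma^\top)^\top,\qquad\delta=\frac{\varpi\rho}{5\Eb R^2}\ge\frac{\rho^{1-q}}{10}.
\]
The residual is $\zeta+j(U/5-\delta R)$, and $|U/5-\delta R|\le1/5$. So all these laws belong to $\Pc_q^{\rm LM}(K)$.

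Under both hypotheses draw $\gamma\sim\Nc(0,I_p/n)$. Let $\Xv$ now have rows $R_iG_i^\top$, and let $\mathbf U=(U_1,\ldots,U_n)^\top$. Given these, the response vector has law $\Nc(j\mathbf U/5,\,I_n+\Xv\Xv^\top/n)$. The Kullback--Leibler divergence between the two mixtures is therefore
\[
\frac1{50}\Eb\big[\mathbf U^\top(I_n+\Xv\Xv^\top/n)^{-1}\mathbf U\big]=\frac1{50}\Eb\min_{v\in\Real^p}\big\{\norm{\mathbf U-\Xv v}^2+n\norm v^2\big\}.
\]
Choose $v=(\rho p)^{-1}\sum_iU_iG_i$ and condition on $\mathbf U$, with $k=\sum_iU_i$. Then $\Eb\norm v^2=k/(\rho^2p)$. A coordinate of $\mathbf U-\Xv v$ has second moment $k/(\rho^2p)$ if $U_i=0$, and $(k+1)/p$ if $U_i=1$. The expected minimum is thus at most
\[
\frac{\Eb[k(k+1)]}p+\frac{2n\Eb k}{\rho^2p}\le\frac{n^2\varpi^2+2n\varpi}p+2=\rho^{2-q}+\frac{2\rho^2}n+2\le5,
\]
using $n^2\varpi=\rho^2p$ and $\rho^2\le n$. By Pinsker's inequality the total variation distance is at most $\sqrt{1/20}<1/4$. Lemma~\ref{lem:two} gives $w_n\ge\delta$.\qed

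\subsection{Proof of Theorem~\ref{thm:glm}}
We may assume that $r$ is smaller than a constant, since otherwise the claims hold with $C$ large. The function $\ell'(z)=1/(1+e^{-z})$ is analytic and bounded by one on $|{\rm Im}\,z|\le\pi/2$. By Cauchy's estimate, for every $m\ge0$,
\begin{equation}\label{eq:cm}
\psi^{(m)}(Z,\theta)[v_1,\ldots,v_m]=c_m(Z,\theta)\,X\prod_{i=1}^mX^\top v_i,\qquad|c_m|\le1.
\end{equation}
In both classes, $\Sigma\succeq4J$ and the matrices $\Sigma,J,V$ have spectra in $[c,C]$. Hence $\sigma\ge c$ and $\norm\varphi_{L^4}\le C\sigma$.

\paragraph{Verification of \ref{Z2}.}
We use Theorem~11 of \citet{CK24} with $q_x=4$ and $q_y=12$. It assumes that $\ell''$ and $\ell'''$ are bounded, that the spectra are bounded as above, and that the covariate marginals and the residual have bounded $L^4$ and $L^{12}$ norms respectively. It states that, with probability at least $1-\delta$,
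\[
\norm{\tilde\theta-\theta_0}\le C\Big\{\sqrt{\frac{d+\log(2/\delta)}n}+\frac{\sqrt d}{n^{2/3}\delta^{1/3}}\Big\},
\]
provided the braced quantity is at most $c$. For $\delta=n^{-1/2}$ the bound is $Cr$. On this event, $\tilde J=\mu^{(1)}(\tilde\theta)$ satisfies $\norm{\tilde J-J}\le Cr$ by \eqref{eq:cm}. Given $\tilde\theta$, the vector $\ell''(X^\top\tilde\theta)^{1/2}X$ has second-moment matrix $\tilde J$ and a bounded $L^4$--$L^2$ constant. Lemma~\ref{lem:mom} gives $\norm{I_d-Q\tilde J}\le Cr$. Thus \ref{Z2} holds with a larger constant and failure probability $2n^{-1/2}$.

\paragraph{Part 1.}
We verify \ref{Z1} with a constant independent of $M$. A $1/2$-net of the sphere with at most $5^d$ points gives
\[
(\Eb\norm X^p)^{1/p}\le(\Eb\norm X^{p+d})^{1/(p+d)}\le10K\sqrt{p+d}.
\]
For $v_i$ independent of $X$,
\[
\Eb[(X^\top v_i)^2\mid X]^{1/2}\le S_i:=|X^\top\Eb v_i|+\sd(v_i)\norm X,\qquad\norm{S_i}_{L^{4m}}\le20K\tnorm{v_i}_m.
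\]
Integrate out the $v_i$ first. By \eqref{eq:cm} and H\"older's inequality, the left side of \eqref{eq:Za} is at most $\norm{u^\top X}_{L^4}\prod_i\norm{S_i}_{L^{4m}}$. For \eqref{eq:Zb}, the Cauchy--Schwarz inequality in $X$ bounds the squared supremum by $\norm\Sigma\,\Eb_X[(u^\top X)^2\prod_{i\ge2}(X^\top v_i)^2]$, and the same calculation applies. Theorem~\ref{thm:z} now holds with $s=4$. If $c$ is so small that $CMr^2\le1/e$, then $\epsilon\le2r$, and the claim follows.

\paragraph{Part 2.}
Let $\epsilon=r+\sqrt n\,r^{q-1}+n^{1/q-1/2}$, which we may assume is at most one. Work conditionally on $\Dc_2$, on $\Ec$, with the notation of the proof of Theorem~\ref{thm:z}. Here $M$ is fixed and $M<q-1\le M+1$. By \eqref{eq:cm} and H\"older's inequality, \eqref{eq:F} holds, and hence so does \eqref{eq:bias}. The order-$M$ Taylor remainder of $\ell'$ at an increment $x$ is at most $2\min(|x|^M,|x|^{M+1})\le2|x|^{q-1}$. Thus $\norm{F(h_0)-h_0}\le Cr^{q-1}$, and the bias is at most $C\epsilon/\sqrt n$.

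Put $p_m=\min(2,q/(m+1))$ and $\kappa_m=n^{1/p_m-1}$. For fixed unit vectors $u,v_1,\ldots,v_m$, \eqref{eq:vbe} and $(\Eb\norm X^q)^{1/q}\le K\sqrt d$ give
\begin{equation}\label{eq:L1}
\Eb|u^\top(\hat F_m-F_m)[v_1,\ldots,v_m]|\le C\kappa_m,\qquad\Eb\norm{(\hat F_m-F_m)[v_1,\ldots,v_m]}\le C\sqrt d\,\kappa_m.
\end{equation}
For $1\le m\le M$ we have $\kappa_mr^m\le\epsilon/\sqrt n$. This is immediate if $p_m=2$, and otherwise
\[
\kappa_mr^m=(r^{q-1})^{\frac m{q-1}}(n^{1/q-1})^{1-\frac m{q-1}}\le r^{q-1}+n^{1/q-1}.
\]

We show by induction over subtrees that $\Eb\norm{\hat v(T)}\le Cr$, and that $\sup_u\Eb|u^\top(\hat v(T)-v(T))|$ is at most $C/\sqrt n$ for a leaf and $C\epsilon/\sqrt n$ otherwise. For a leaf, use \eqref{eq:F} and \eqref{eq:L1}. For a root with $m\ge1$ children, independence gives $\Eb\norm{\hat v(T)}\le C(1+\sqrt d\,\kappa_m)r^m\le Cr$. In a fixed direction, the first term of \eqref{eq:tele} has $L^1$ norm at most $C\kappa_mr^m$. Each remaining term, after conditioning on its other arguments, has $L^1$ norm at most $C\norm{F_m}r^{m-1}/\sqrt n\le Cr/\sqrt n$. This completes the induction.

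The number of trees is bounded, and the one-vertex tree is treated as in Theorem~\ref{thm:z}. Hence $\Eb[\Delta\mid\Dc_2]\le C\epsilon$ on $\Ec$. Apply Proposition~\ref{prop:acc} with $t=C\sqrt\epsilon$ and $s=4$.\qed

\subsection{Proof of Theorem~\ref{thm:glmlow}}
We perturb a Gaussian design along a hidden direction, as in non-Gaussian component analysis \citep{DKS17}. Here that direction is also the direction of the slope vector. The perturbation oscillates too fast to be detected, but it shifts the intercept.

\paragraph{Construction.}
Put $p=d-1$, $a=\sqrt{p/(32n)}<1/4$ and $\Lambda=\sqrt{8\log n}\ge2$. Choose
\[
(\rho,\varpi)=(1,a^2)\ \text{ for part 1},\qquad(\rho,\varpi)=(\Lambda/a,\,(a/\Lambda)^q)\ \text{ for part 2}.
\]
In both cases $\varpi\le a^2$ and $\varpi\rho^2\le1$. Under a reference law $P_*$, let $G\sim\Nc(0,I_p)$, $U\sim{\rm Bernoulli}(\varpi)$ and a uniform sign $y$ be independent. Put $R=\rho^U$, $X=R(1,G^\top)^\top$ and $Y=(1+y)/2$. We reveal $(G,U,y)$ to the statistician, which can only help. For $u\in\{\pm p^{-1/2}\}^p$ and $j\in\{0,1\}$, let $P_{j,u}$ have $P_*$-density
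\[
f_{j,u}=1+a\,y\sin S+\frac j4\,U\sin(\Lambda S),\qquad S=u^\top G.
\]
This function lies in $[1/2,3/2]$ and integrates to one conditionally on $U$.

\paragraph{Membership in the classes.}
The moment conditions follow from $f_{j,u}\le3/2$, with $R=1$ in part 1 and $\Eb R^q\le2$ in part 2. The logistic risk is strictly convex, equals $\log2$ at zero, and satisfies
\[
\Eb\log(1+e^{-yX^\top\theta})\ge\tfrac14\Eb_*|X^\top\theta|\ge c\norm\theta.
\]
So $\theta_0$ exists and $\norm{\theta_0}\le C$. Given $U=0$, the vector $X$ is isotropic under $P_*$, with marginal fourth moments at most $3$. By the Cauchy--Schwarz and Chebyshev inequalities, $\Eb_*[(w^\top X)^2\one\{U=0,|X^\top\theta_0|\le C'\}]\ge1/4$ for all unit $w$ and a universal $C'$. On that event, $\ell''(X^\top\theta_0)$ and $(Y-\ell'(X^\top\theta_0))^2$ are bounded below. Hence $J,V\succeq cI_d$.

\paragraph{Indistinguishability.}
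We have $\Eb_*f_{j,u}^2\le1+a^2+\varpi/16\le1+p/(16n)$. With $D_u=f_{1,u}-f_{0,u}$,
\[
\Eb_*[D_uD_{u'}]=\frac\varpi{16}\,e^{-\Lambda^2}\sinh(\Lambda^2u^\top u').
\]
This is always at most one, and it is at most $e^{-\Lambda^2/2}=n^{-4}$ when $|u^\top u'|\le1/2$. By Lemma~\ref{lem:hybrid}, the two mixtures over uniform $u$ are within $1/n$ in total variation.

\paragraph{The parameter under $P_{0,u}$.}
The mean score at $\theta$ is $\frac12\Eb[X\{y-\tanh(X^\top\theta/2)\}]$. At $\theta=(0,\lambda u^\top)^\top$, its intercept coordinate vanishes by oddness in $S$. Its slope components orthogonal to $u$ vanish by independence. The remaining equation is
\[
ae^{-1/2}\,\Eb_*R=\Eb_*[RS\tanh(\lambda RS/2)].
\]
The left side lies in $[0.6a,0.9a]$. At $\lambda=a/2$, the right side is at most $\lambda\Eb_*R^2/2\le a/2$. At $\lambda=3a$, it is at least $\Eb_*[S\tanh(\lambda S/2)]\ge\lambda/2-\lambda^3/8>a$. So there is a solution $\lambda\in[a/2,3a]$, and $\tau(P_{0,u})=0$.

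\paragraph{The parameter under $P_{1,u}$.}
By parity, the mean score under $P_{1,u}$ at the same point $(0,\lambda u^\top)^\top$ is
\[
-\frac{\varpi\rho}8\,h(\lambda\rho)\,\ev_1,\qquad h(t)=\Eb_*[\sin(\Lambda S)\tanh(tS/2)].
\]
The classical integral $\tanh(ts/2)=\frac2t\int_0^\infty\frac{\sin(xs)}{\sinh(\pi x/t)}\,dx$ and Fubini's theorem give
\[
h(t)=\frac1t\int_0^\infty\frac{e^{-(\Lambda-x)^2/2}-e^{-(\Lambda+x)^2/2}}{\sinh(\pi x/t)}\,dx\ge\frac1t\,e^{-\pi\Lambda/t}.
\]
For the inequality, note that the integrand is nonnegative. On $[\Lambda-1,\Lambda]$ its numerator is at least $1/2$ and its denominator is at most $e^{\pi\Lambda/t}/2$.

Let $H$ be the Hessian of the risk under $P_{1,u}$, averaged along the segment between the two parameters. The difference of the parameters is $H^{-1}$ times the score above. As $H$ is positive definite, $(H^{-1})_{11}\ge1/H_{11}\ge4/\Eb R^2\ge2$. Therefore
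\[
|\tau(P_{1,u})|\ge\frac{\varpi\rho}4\,h(\lambda\rho)\ge\frac\varpi{12a}\exp\Big(-\frac{2\pi\Lambda}{a\rho}\Big).
\]
The last expression equals $(a/12)e^{-2\pi\Lambda/a}$ in part 1 and $e^{-2\pi}a^{q-1}\Lambda^{-q}/12$ in part 2. Lemma~\ref{lem:two} gives both bounds.\qed

\section{Useful Lemmas}
\begin{lemma}[Symmetrized products]\label{lem:chain}
Let $(X_i,\eta_i)\in\Real^d\times\Real$ be i.i.d.\ with $\Eb[XX^\top]=I_d$, $\sup_u\norm{u^\top X}_{L^4}\le K$ and $\sup_u\norm{\eta\,u^\top X}_{L^2}\le\nu$. Put $W_i=X_iX_i^\top-I_d$ and $g_i=\eta_iX_i-\Eb[\eta X]$. Let $j\ge2$, let $\xi$ be a unit vector, and let $A_1,\ldots,A_j$ be fixed matrices of norm at most one. Then the sum over all permutations of $\{1,\ldots,j\}$,
\[
H=\sum_\pi\xi^\top A_1W_{\pi(1)}A_2\cdots W_{\pi(j-1)}A_j\,g_{\pi(j)},
\]
satisfies
\[
\Eb H^2\le j\cdot j!\;\nu^2\prod_{l=0}^{j-2}K^4\big(d+l\sqrt d\big).
\]
\end{lemma}
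\begin{proof}
Define $v(\emptyset)=A_1^\top\xi$ and, for sets $S$ of size $1\le l\le j-1$,
\[
v(S)=A_{l+1}^\top\sum_{i\in S}X_iX_i^\top v(S\setminus\{i\}).
\]
Let $H^\circ=\sum_{i=1}^j\eta_iX_i^\top v(\{1,\ldots,j\}\setminus\{i\})$. This is $H$ with every factor left uncentered. If $\Eb_i$ integrates out observation $i$, then $H=\prod_i({\rm id}-\Eb_i)H^\circ$, and this operator is an orthogonal projection in $L^2$. Writing $a_l=\Eb\norm{v(S)}^2$ for $|S|=l$, we get
\[
\Eb H^2\le\Eb(H^\circ)^2\le j^2\nu^2a_{j-1}.
\]
Since $a_0\le1$, it suffices to prove
\begin{equation}\label{eq:rec}
a_l\le lK^4\big(d+(l-1)\sqrt d\big)a_{l-1}.
\end{equation}

Write $v_i=v(S\setminus\{i\})$, which does not depend on $X_i$. Then
\[
a_l\le\sum_{i,k\in S}\Eb\big[(X_i^\top v_i)(X_i^\top X_k)(X_k^\top v_k)\big].
\]
Since $\Eb\norm X^4\le K^4d^2$, the Cauchy--Schwarz inequality in $X_i$ bounds each of the $l$ diagonal terms by $K^4d\,a_{l-1}$. For $i\ne k$, the integrand vanishes unless $X_i$ and $X_k$ are both nonzero. In that case its absolute value is at most
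\[
\frac12\,|X_i^\top X_k|\Big\{(X_i^\top v_i)^2\frac{\norm{X_i}}{\norm{X_k}}+(X_k^\top v_k)^2\frac{\norm{X_k}}{\norm{X_i}}\Big\},
\]
which is the weighting used in Schur's test. Integrate the first summand over $X_i$ alone, so that $v_i$ and $X_k$ are fixed. H\"older's inequality with exponents $(4,2,4)$ gives
\[
\Eb_i\Big[\frac{|X_i^\top X_k|}{\norm{X_k}}\,(X_i^\top v_i)^2\,\norm{X_i}\Big]\le K\cdot K^2\norm{v_i}^2\cdot K\sqrt d.
\]
The second summand is symmetric. So each of the $l(l-1)$ off-diagonal terms is at most $K^4\sqrt d\,a_{l-1}$, which proves \eqref{eq:rec}.
\end{proof}

The next lemma combines median-of-means with a VC bound, following \citet{Dep20}. Related covariance estimators under fourth moments are given by \citet{AZ22} and \citet{OR22}. We include a proof because we need a relative error bound.

Given $X_1,\ldots,X_N$ with $n/8\le N\le n$, let $k$ be the smallest odd integer above $C_0(d+\log n)$, where $C_0$ is a large universal constant. Let $S_1,\ldots,S_k$ be the sample second-moment matrices of $k$ disjoint blocks of size $m=\lfloor N/k\rfloor$. For positive definite $S$ put
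\[
\mathcal L(S)=\sup_u\Big|\frac{{\rm median}_b\,(u^\top S_bu)}{u^\top Su}-1\Big|.
\]
In a fixed enumeration of the rational positive definite matrices, let $\tilde\Sigma$ be the first with $\mathcal L(\tilde\Sigma)\le\inf\mathcal L+1/n$.

\begin{lemma}\label{lem:mom}
Let the $X_i$ be i.i.d.\ with $\Sigma=\Eb[XX^\top]$ invertible and $\sup_u\norm{u^\top\Sigma^{-1/2}X}_{L^4}\le K$. There are universal $c,C$ such that, if $K^2r\le c$, then with probability at least $1-1/n$,
\[
\norm{\Sigma^{1/2}\tilde\Sigma^{-1}\Sigma^{1/2}-I_d}\le CK^2r\quad\text{and}\quad\frac1N\sum_{i=1}^NX_iX_i^\top\succeq\Sigma/8.
\]
\end{lemma}
\begin{proof}
Let $t=2K^2/\sqrt m$, so that $1/n\le t\le CK^2r\le1/4$. Call block $b$ \emph{bad for $u$} if
\[
(u^\top(S_b-\Sigma)u)^2-t^2(u^\top\Sigma u)^2>0.
\]
For fixed $u$ this has probability at most $1/4$, by Chebyshev's inequality. A class of sets defined by one polynomial inequality of bounded degree in $d$ real parameters has VC dimension $O(d)$ \citep{GJ95}. The VC inequality \citep[Theorem~8.3.23]{Ver18} and the bounded differences inequality therefore show that, with probability at least $1-1/n$, the fraction of bad blocks is at most $1/4+C\sqrt{(d+\log n)/k}<1/2$ for all $u$ simultaneously.

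On this event $\mathcal L(\Sigma)\le t$ and $\mathcal L(\tilde\Sigma)\le2t$. Hence $u^\top\Sigma u/u^\top\tilde\Sigma u\in[1-4t,1+4t]$ for all $u$, which is the first claim. For each $u$, the blocks that are not bad contain at least $N/4$ observations, and each satisfies $u^\top S_bu\ge\frac34u^\top\Sigma u$. This gives the second claim.
\end{proof}

\begin{lemma}[Two priors]\label{lem:two}
Suppose two priors on $\Pc$ are supported on $\{\tau=0\}$ and $\{|\tau|\ge\delta\}$ respectively, and the induced laws of the sample are within $1/4$ in total variation. Then $w_n(\Pc)\ge\delta$.
\end{lemma}
\begin{proof}
Take an interval with coverage at least $0.9$ on $\Pc$. Under the first mixture it contains $0$ with probability at least $0.9$, and it meets $\{|x|\ge\delta\}$ with probability at least $0.65$. So its length is at least $\delta$ with probability at least $0.55$ under that mixture, and hence under some $P\in\Pc$.
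\end{proof}

\begin{lemma}[Hidden directions]\label{lem:hybrid}
Let $p\ge128\log n$ and let $u$ be uniform on $\{\pm p^{-1/2}\}^p$. Let $P_{j,u}$, $j\in\{0,1\}$, have densities $f_{j,u}$ with respect to $P_*$ such that $\Eb_*f_{j,u}^2\le1+p/(16n)$. Put $D_u=f_{1,u}-f_{0,u}$. Suppose that $\Eb_*[D_uD_{u'}]$ is always at most one, and is at most $n^{-4}$ when $|u^\top u'|\le1/2$. Then the total variation distance between $\Eb_uP_{0,u}^{\otimes n}$ and $\Eb_uP_{1,u}^{\otimes n}$ is at most $1/n$.
\end{lemma}
\begin{proof}
We change one observation at a time. Let $\Pi_i=\Eb_u[P_{1,u}^{\otimes i}\otimes P_{0,u}^{\otimes(n-i)}]$, and let $Z_{-i}$ be the sample without its $i$th member. The joint law of $(u,Z_{-i})$ is the same in the experiments defining $\Pi_{i-1}$ and $\Pi_i$. Let $u'$ be a conditionally independent copy of $u$ given $Z_{-i}$. Then
\begin{align*}
4\,{\rm TV}(\Pi_{i-1},\Pi_i)^2&=\Big(\Eb\big\|\Eb[D_u\mid Z_{-i}]\big\|_{L^1(P_*)}\Big)^2\le\Eb\big\|\Eb[D_u\mid Z_{-i}]\big\|^2_{L^2(P_*)}\\
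&=\Eb\big[\Eb_*[D_uD_{u'}]\big]\le n^{-4}+\Pb(|u^\top u'|>1/2).
\end{align*}
To bound the last probability, consider a reference experiment in which $Z_{-i}\sim P_*^{\otimes(n-1)}$ is independent of $u$, while $u'$ is drawn from $Z_{-i}$ by the same kernel as before. There $u$ and $u'$ are independent, so Hoeffding's inequality bounds the probability of $|u^\top u'|>1/2$ by $2e^{-p/8}$. The likelihood ratio of the actual experiment to the reference one is a product of $n-1$ densities $f_{j,u}(Z_l)$. Its second moment is at most $(1+p/(16n))^n\le e^{p/16}$. By the Cauchy--Schwarz inequality,
\[
\Pb(|u^\top u'|>1/2)\le\sqrt2\,e^{-p/32}\le\sqrt2\,n^{-4}.
\]
Hence ${\rm TV}(\Pi_{i-1},\Pi_i)\le n^{-2}$. Summing over $i$ proves the lemma.
\end{proof}

\end{document}
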